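# Exactly two primary solitons at every lattice spacing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every positive parameter, the standard map has exactly two increasing homoclinic orbits going once around the cylinder, and that both are transversal. We prove the same for the one-humped homoclinic orbits of the area-preserving Hénon map and of the stationary discrete nonlinear Schrödinger equation (DNLS) with any power or with logarithmic nonlinearity. It follows that the DNLS ground state on $\mathbb Z$ is unique and site-centred at every frequency. It also follows that the optimal island shape in the parabolic Anderson model is unique for every parameter and dimension, which answers a question of Gärtner, König and Molchanov. The proof counts complex solutions in a singular limit and shows that the count does not depend on the lattice spacing.

## 1. Results and previous work

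Write $\Delta x_n=x_{n+1}-2x_n+x_{n-1}$. The parameter $b>0$ plays the role of the squared lattice spacing. A solution is *nondegenerate* if the linearised equation has no nonzero solution tending to $0$ at both ends. For a homoclinic orbit, this means that the stable and unstable manifolds cross transversally.

The orbits of the standard map $(x,y)\mapsto(x+y+b\sin x,\ y+b\sin x)$ are the solutions of
$$\Delta x_n=b\sin x_n. \tag{1}$$
A *monotone kink* is a nondecreasing solution with limit $0$ at $-\infty$ and $2\pi$ at $+\infty$.

**Theorem 1.** For every $b>0$ there are exactly two monotone kinks up to shifts. One is site-centred, $x_{-n}=2\pi-x_n$. The other is bond-centred, $x_{-1-n}=2\pi-x_n$. Both are nondegenerate.

Next fix $\sigma\ge0$ and consider
$$\Delta u_n+h(u_n)=0,\qquad h(u)=b\,u\,\frac{u^\sigma-1}{\sigma}. \tag{2}$$
Formulas at $\sigma=0$ are understood as limits, so that $h(u)=bu\log u$ in that case. A *pulse* is a positive solution tending to $0$ at $\pm\infty$. It is *unimodal* if it is first nondecreasing and then nonincreasing.

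**Theorem 2.** For all $\sigma\ge0$ and $b>0$ there are exactly two unimodal pulses up to shifts. One is site-centred, $u_{-n}=u_n$. The other is bond-centred, $u_{-1-n}=u_n$. Both are nondegenerate.

For $\sigma>0$ and $\omega=b/\sigma$, the sequence $v=\omega^{1/\sigma}u$ solves the DNLS equation $-\Delta v+\omega v=v^{1+\sigma}$. For $\sigma=1$, the sequence $x=bu-1-b/2$ solves $x_{n+1}+x_{n-1}=a-x_n^2$ with $a=b^2/4-1$. Hence **the two primary homoclinic orbits of the area-preserving Hénon map are transversal for every $a>-1$**, which is the whole range in which the saddle exists.

An *action ground state* is a solution of DNLS that minimises $(\|\nabla v\|_2^2+\omega\|v\|_2^2)/\|v\|_{2+\sigma}^2$. A *normalized ground state* minimises $\frac12\|\nabla v\|_2^2-\frac1{2+\sigma}\|v\|_{2+\sigma}^{2+\sigma}$ at fixed mass $\|v\|_2^2$.

**Theorem 3.**

(a) For all $\sigma,\omega>0$, the action ground state on $\mathbb Z$ is unique up to shifts and a constant phase. It is the site-centred pulse. In particular the Peierls–Nabarro barrier, the action of the bond-centred pulse minus that of the site-centred one, is strictly positive. Every normalized ground state is, up to phase, a site-centred pulse for some $\omega$.

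(b) For all $d\ge1$ and $\varrho>0$, the functional
$$H_d(p)=\|\nabla\sqrt p\|_2^2-\varrho\sum_x p(x)\log p(x)$$
on probability measures on $\mathbb Z^d$ has a unique minimiser up to shifts. This minimiser has a single maximum point.

**Theorem 4.** Consider the lattice $\varepsilon\mathbb Z^d$, with difference quotients as derivatives and sums weighted by $\varepsilon^d$. For all small $\varepsilon$, the following are unique up to lattice translations and phase, and are symmetric about a lattice site:

(a) the normalized ground state of a given mass $\mu$, if $d=1$ and $0<\sigma<4$;

(b) the action ground state of a given frequency $\omega$, if $d\in\{2,3\}$ and $\sigma=2$.

### Previous results

*Standard map.* For small $b$ the splitting angle is exponentially small. Lazutkin found its asymptotics in 1984, and Gelfreich [Ge] gave the proof, which yields transversality for sufficiently small $b$. Large $b$ is covered by the anti-integrable limit [AA]. The recent paper [BGM] treats generalized standard maps in the near-integrable regime, provided a certain constant is nonzero.

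*Hénon map.* The question goes back to Devaney and Nitecki [DN]. Transversal homoclinic points were obtained on explicit half-lines of parameters by Fontich [Fo] and, with computer assistance, by Kirchgraber and Stoffer [KS]. The limit $a\to-1$ is studied in [GS].

*DNLS.* Both symmetric pulses were known to exist [He]. Near the continuum limit, on-site and off-site states were constructed in [BP, JW]. For the cubic equation with $d\le3$, Jenkinson and Weinstein [JW] proved an exponentially small upper bound on the barrier and predicted that the on-site state is the ground state. Theorems 3(a) and 4(b) confirm this in the sense of least action.

*Parabolic Anderson model.* For double-exponential potentials, the minimisers of $H_d$ describe the islands on which the solution concentrates. Gärtner and den Hollander [GH] proved uniqueness for large $\varrho$. The main theorem of Gärtner, König and Molchanov [GKM] assumes uniqueness and a single maximum (their Assumption (M)). They state in §1.3 that uniqueness for all $\varrho$ is open. By the duality [GKM, (3.21)], Theorem 3(b) shows that Assumption (M) always holds.

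To my knowledge, Theorems 1–3 were not known on the full parameter range, and the uniqueness in Theorem 4 is new. The proofs are qualitative: they give no lower bound on the splitting angle.

### Method

Our argument resembles the singular-limit scheme of Barbera, Boni, Dovetta and Tentarelli [BBDT]; see also [Do]. One treats the edge length as a parameter, proves compactness modulo translations by excluding vanishing and splitting, and identifies the states in a limit where the problem is understood.

The fine-mesh limit of [BBDT] identifies a state only up to an unknown translation, and our questions are about precisely that translation. For Theorems 1–3 we use the coarse-mesh limit $b\to\infty$, in the spirit of [AA]. The new ingredient is a class of *complex* solutions that is both open and compact modulo shifts. Complex zeros have positive multiplicity, so none can appear or disappear as $b$ varies. Using the reality of all complex intersections to study real Hénon maps has a precedent in [BS]. For Theorem 4 we first fix the translation and then use the fine-mesh limit directly.

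We will often use the following fact.

**Lemma 1.** Let $0<q<1$. If $w_n\ge0$ is bounded and $w_{n+1}+w_{n-1}\ge(q+q^{-1})w_n$ for all $n\ge N$, then $w_n\le qw_{n-1}$ for all $n\ge N$.

*Proof.* The bounded sequence $v_n=w_n-qw_{n-1}$ satisfies $v_{n+1}\ge v_n/q$, so it is never positive. ∎

## 2. A continuation principle

Both problems are holomorphic recursions $E_b(z_{n-1},z_n,z_{n+1})=0$.

- For kinks, $z$ solves (1) and has limits $0$ and $2\pi$. Put $f_n=z_{n+1}-z_n$. Reflection means $z_n\mapsto2\pi-z_{-n}$.
- For pulses, put $f_n=u_n=e^{-z_n}$. The boundary condition is $\operatorname{Re}z_n\to+\infty$, and reflection means $z_n\mapsto z_{-n}$. Equation (2) becomes
$$e^{z_n-z_{n+1}}+e^{z_n-z_{n-1}}=W(z_n),\qquad W(z)=2+b\,\frac{1-e^{-\sigma z}}{\sigma}. \tag{3}$$

In each case we will define a set $\mathcal A_b$ of *admissible* complex solutions satisfying the boundary conditions. It is invariant under shifts, reflection and conjugation. Its real elements are exactly the monotone kinks or the unimodal pulses.

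Say that $z^j\to z$ *tightly* if the convergence is pointwise and the boundary conditions hold uniformly in $j$. Call $b$ *good* if $\mathcal A_b$ consists of the shifts of two real nondegenerate solutions, one site-centred and one bond-centred. We will verify four properties.

**(T) Tails.** For $b$ in any compact interval there are holomorphic maps $T_b^\pm:D^\pm\to D^\pm$, real on the real axis and jointly continuous in $b$ and the variable. For kinks, $D^-$ and $D^+$ are discs about $0$ and $2\pi$. For pulses, both are a right half-plane. The following statements hold, as do their mirror images for $T^-$.

1. An orbit $z_{n+1}=T^+(z_n)$, $n\ge N$, solves the recursion for $n>N$ and satisfies the boundary condition, with $|f_n|\le Ce^{-c(n-N)}$ uniformly.
2. An admissible solution with $z_n\in D^+$ for all $n\ge N$ is such an orbit.
3. Along a real orbit, the decaying solutions $\psi$ of the linearised equation are those with $\eta_{n+1}=(T^+)'(z_n)\eta_n$. Here $\psi=\eta$ for kinks and $\psi=u\eta$ for pulses.

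Given $N$, let $F_b(z_{-N},\dots,z_N)\in\mathbb C^{2N+1}$ consist of the equations at the sites $|n|\le N$, with $z_{\pm(N+1)}=T_b^\pm(z_{\pm N})$. We identify a zero of $F_b$ with its extension by the tail maps.

By (T), convergent zeros converge tightly. Conversely, a tightly convergent sequence of admissible solutions is a convergent sequence of zeros, for any large fixed $N$. A real zero has invertible Jacobian exactly when it is nondegenerate.

**(O) Openness.** If $z\in\mathcal A_b$ and $N$ is large, then all zeros of $F_{b'}$ near $z$ are admissible, for $b'$ near $b$.

**(C) Compactness.** If $z^j\in\mathcal A_{b_j}$ and $b_j\to b\in(0,\infty)$, then after shifts a subsequence converges tightly to an element of $\mathcal A_b$.

**(L) Limit.** All large $b$ are good.

**Proposition 2.** If (T), (O), (C) and (L) hold, then every $b>0$ is good.

*Proof.* We use two standard facts about holomorphic maps from an open subset of $\mathbb C^m$ to $\mathbb C^m$ [Ch]. Through a non-isolated zero there passes a nonconstant holomorphic disc of zeros. An isolated zero has a multiplicity at least $1$, which equals $1$ exactly when the Jacobian is invertible, and small perturbations preserve the total multiplicity nearby.

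*Admissible solutions are isolated.* The non-isolated elements of $\mathcal A_b$ form a closed, shift-invariant set. Suppose it is nonempty. By (C) and (T), the function $\sum_n|f_n|^2$ attains its maximum over this set at some $z$. Take a small nonconstant holomorphic disc of zeros centred at $z$. By (O), it lies in the same set. The mean of $|f_n|^2$ over a circle exceeds its value at the centre unless $f_n$ is constant. So all $f_n$ are constant on the disc. Then the disc is constant, a contradiction.

*The good set is open.* Let $b$ be good, with solutions $X$ and $Y$. The implicit function theorem and (O) continue them, locally uniquely, to admissible solutions with invertible Jacobian for $b'$ near $b$. By local uniqueness, the continuations are fixed by conjugation and by the respective reflections. By (C), their shifts exhaust $\mathcal A_{b'}$ for $b'$ near $b$.

*The good set is closed.* Let good parameters $b_j$ tend to $b>0$, with solutions $X^j,Y^j$ centred at $0$ and $-\frac12$. In a tightly convergent sequence of symmetric solutions, the centres of symmetry stay bounded. So by (C), along a subsequence, $X^j\to X$ and $Y^j\to Y$, where $X,Y\in\mathcal A_b$ are real and have the same symmetries. The shifts of $X$ and $Y$ are pairwise distinct, because two centres of symmetry would force periodicity.

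Let $z\in\mathcal A_b$ have multiplicity $m\ge1$. Then $F_{b_j}$ has $m$ zeros converging to $z$, counted with multiplicity. They are admissible by (O). Since $b_j$ is good, they are $m$ distinct simple zeros, and each is a bounded shift of $X^j$ or $Y^j$. Hence $z$ is a shift of $X$ or $Y$, and $m=1$. So $b$ is good.

The proposition follows from (L) and the connectedness of $(0,\infty)$. ∎

The proof also shows that the two solutions depend continuously on $b$, in the sense of tight convergence.

## 3. Kinks: proof of Theorem 1

Write $z_n=a_n+iy_n$, so that
$$\Delta a_n=b\cosh y_n\,\sin a_n,\qquad \Delta y_n=b\cos a_n\,\sinh y_n. \tag{4}$$
Call a solution with limits $0$ and $2\pi$ *admissible* if $a_n$ is nondecreasing.

Then $a$ is strictly increasing. Indeed, if $a_n=a_{n+1}$, then $\Delta a_n\le0\le\Delta a_{n+1}$. By (4) this forces $\sin a_n=0$, and then $a$ is constant.

**(T).** Apply the holomorphic stable manifold theorem, with parameter, at the saddle $0$. It gives a tail map $T$ on a small disc about $0$, with $0<T'(0)<1$. By uniqueness $T$ is odd and real. Put $T^-=T$ and $T^+(\zeta)=2\pi+T(\zeta-2\pi)$.

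**(O).** Being odd and real, $T$ preserves the imaginary axis. On a small disc we have $0<\operatorname{Re}T'<1$. Hence $0<\operatorname{Re}T(\zeta)<\operatorname{Re}\zeta$ whenever $\operatorname{Re}\zeta>0$. So a zero of $F$ is admissible as soon as $0<a_{-N}<\dots<a_N<2\pi$, which is an open condition.

**(C).** Let $M=\max|y_n|$. Since $|\sin z_n|\ge\sinh|y_n|$, equation (1) gives
$$b\sinh M\le 2\pi+4M. \tag{5}$$
So $M$ is bounded when $b$ is bounded below.

Shift so that $a_{-1}<\pi\le a_0$. By (4), $\delta=a_0-a_{-1}$ is the largest increment of $a$, and
$$b\sum_{n<0}\sin a_n\le\delta,\qquad b\sum_{n\ge0}|\sin a_n|\le\delta. \tag{6}$$
If $\delta<\pi/2$, then some $a_n$ lies in $[\pi/4,3\pi/4]$. Thus $\delta\ge\min(\pi/2,b/2)$ in all cases.

Take a pointwise convergent subsequence. The limit solves (4), and its real part is nondecreasing and nonconstant. By (6), its real part tends to $0$ or $\pi$ at $-\infty$. In the second case $a_{-2}=a_{-1}=\pi$, and (4) would make $a$ constant. So the limit at $-\infty$ is $0$, and likewise the limit at $+\infty$ is $2\pi$.

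By monotonicity, the $a^j$ attain these limits uniformly in $j$. In particular $\cos a_n^j\ge\frac12$ outside a fixed interval. There (4) gives
$$|y^j_{n+1}|+|y^j_{n-1}|\ge(2+b_j/2)|y^j_n|,$$
and Lemma 1 gives uniform decay of $y^j$.

**(L).** As $b\to\infty$, (5) and (1) give $\sup_n|\sin z_n|\to0$, uniformly on $\mathcal A_b$. So for large $b$, each admissible $z$ is within $\frac12$ in the sup norm of a nondecreasing pattern with values in $\{0,\pi,2\pi\}$.

The difference $w$ of two solutions near the same pattern satisfies $\Delta w_n=bc_nw_n$ with $|c_n|\ge\frac12$. Hence $w=0$ if $b>8$. Comparing $z$ with $\bar z$ shows that $z$ is real. The same estimate gives nondegeneracy.

The increments $f_n>0$ satisfy $f_{n+1}+f_{n-1}=(2+b\cos\xi_n)f_n$ for some $\xi_n\in[z_n,z_{n+1}]$. So the pattern contains $\pi$ at most once. This leaves two patterns up to shifts, and we place their first nonzero entry at $n=0$.

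Conversely, for large $b$, inverting the sine in $\sin z_n=\Delta z_n/b$ gives a contraction near each of the two patterns. Its fixed point is real, and it is symmetric by uniqueness. For $n\le-1$ it satisfies $\Delta z_n=bc_nz_n$ with $c_n\ge\frac12$. By Lemma 1, $|z_{n-1}|\le q|z_n|$ for $n\le0$, with $q<1$. The recursion then shows that all these $z_n$ have the sign of $z_0>0$. By symmetry, $z$ is a monotone kink.

Proposition 2 now proves Theorem 1. ∎

## 4. Pulses: proof of Theorem 2

### 4.1 The admissible class

Put
$$r_n=|u_n|,\qquad\theta_n=\operatorname{Im}z_n,\qquad\varphi_n=\theta_n-\theta_{n-1},\qquad S(\theta)=\frac{\sin\sigma\theta}{\sigma}.$$
A solution of (3) with $r_n\to0$ at both ends is *admissible* if it or its conjugate is of one of two types.

- **Type R:** $z$ is real and $u$ is unimodal.
- **Type I:** $\sigma|\theta_n|<\pi$ and $0<\varphi_n<\pi$ for all $n$.

The imaginary part of (3) reads
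$$r_{n-1}\sin\varphi_n-r_{n+1}\sin\varphi_{n+1}=b\,r_n^{1+\sigma}S(\theta_n). \tag{7}$$
Multiply by $r_n$ and sum. For every solution with $r_n\to0$ at both ends we get
$$r_{n-1}r_n\sin\varphi_n=b\sum_{k\ge n}r_k^{2+\sigma}S(\theta_k)=-b\sum_{k<n}r_k^{2+\sigma}S(\theta_k). \tag{8}$$
Hence $\theta$ changes sign for type I, and we can shift so that $\theta_{-1}<0\le\theta_0$.

At a maximum of $r$ we have $|W(z_n)|\le2$. With $x=\operatorname{Re}z$, we also have $\operatorname{Re}W(z)\ge W(x)$ and $|W(z)-2|\ge-bx$. Therefore
$$1\le\max_n r_n\le e^{4/b}. \tag{9}$$

### 4.2 Tails

**Lemma 3.** Let $\gamma>0$, $c=1-e^{-\gamma}$ and $R\ge4/c^2$, and suppose $W(R)\ge2\cosh\gamma$. There is a holomorphic function $P$ on $\{\operatorname{Re}\zeta>R-\gamma\}$, jointly continuous in $(b,\zeta)$, with
$$\operatorname{Re}P\ge\gamma,\qquad|\operatorname{Im}P|<\pi/2,\qquad|P'|\le c/3,$$
such that $T=\mathrm{id}+P$ has the following properties.

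- If $\operatorname{Re}z_0>R-\gamma$, then $z_n=T^n(z_0)$ is the only sequence starting at $z_0$ that satisfies (3), $\operatorname{Re}z_n\ge R$ and $|\varphi_n|\le\pi$ for all $n\ge1$.
- $T$ preserves the real axis and each strip $0<\pm\operatorname{Im}\zeta<\pi/\sigma$.

*Proof.* Consider the complete convex set of sequences $(p_n)_{n\ge1}$ with $\operatorname{Re}p_n\ge\gamma$ and $\|p\|=\sup_n e^{-\gamma n}|p_n|<\infty$. Put $z_n=\zeta+p_1+\dots+p_n$ and
$$\Gamma(p)_n=\operatorname{Log}\big(W(z_n)-e^{-p_{n+1}}\big).$$
For $x=\operatorname{Re}z>0$ we have $\operatorname{Re}W(z)-2\ge W(x)-2\ge x|W'(z)|$. So the quantity under the logarithm has real part at least $\max(e^\gamma,R|W'(z_n)|)$. Its modulus is at most $C(1+|z_n|)$. Thus $\Gamma$ preserves the set, and its variations satisfy
$$|\delta\Gamma_n|\le|\delta z_n|/R+e^{-2\gamma}|\delta p_{n+1}|.$$
Consequently
$$\|\delta\Gamma\|\le \frac{e^{-\gamma}}R|\delta\zeta|+\Big(\frac1{Rc}+1-c\Big)\|\delta p\|\le\frac{e^{-\gamma}}R|\delta\zeta|+\Big(1-\frac{3c}4\Big)\|\delta p\|.$$
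Let $P(\zeta)$ be the first coordinate of the fixed point. The bounds on $P$ follow. Holomorphy and continuity follow from the locally uniform convergence of the iterates.

Conversely, let $z$ be a sequence as in the first property, with increments $p_n=z_n-z_{n-1}$. Lemma 1 gives $\operatorname{Re}p_n\ge\gamma$. Then (3) and $|\varphi_n|\le\pi$ give $p=\Gamma(p)$. The bound $|p_n|\le C+\log(1+|z_n|)$ implies polynomial growth, so $p$ is the fixed point. Applying this uniqueness to shifted sequences gives $z_{n+1}=T(z_n)$.

The function $W$ is real on the real axis and, if $\sigma>0$, on the lines $\operatorname{Im}\zeta=\pm\pi/\sigma$. Hence $P$ is real there too. Since $\operatorname{Re}T'>0$, the function $\operatorname{Im}T$ increases strictly along vertical lines. So $T$ preserves the strips. ∎

For $b$ in a compact interval, choose $\gamma$ small and then $R$ large. This gives the first two parts of (T).

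For the third part, the relation $\eta_{n+1}=T'(z_n)\eta_n$ defines a solution of the linearised equation, and $\psi=u\eta$ decays because $(1-c)(1+c/3)<1$. Any two decaying solutions have zero Wronskian, so they are proportional.

### 4.3 Two lemmas on real pulses

Let $g(u)=2u-h(u)$, so that $u_{n+1}+u_{n-1}=g(u_n)$. Since $h''(u)=b(1+\sigma)u^{\sigma-1}$, the function $g$ is strictly concave. The linearised operator is
$$(L\psi)_n=g'(u_n)\psi_n-\psi_{n+1}-\psi_{n-1}.$$
We have $Lu=-bu^{1+\sigma}$. For $e_n^\pm=u_n-u_{n\pm1}$, concavity gives
$$(Le^\pm)_n=g(u_{n\pm1})-g(u_n)-g'(u_n)(u_{n\pm1}-u_n)<0\quad\text{if }e^\pm_n\ne0. \tag{10}$$

**Lemma 4.** If a pulse is not unimodal, there are a site $m$ and finitely supported sequences $\chi_-$ and $\chi_+$, supported in $\{n<m\}$ and $\{n>m\}$ respectively, with $\langle L\chi_\pm,\chi_\pm\rangle<0$.

*Proof.* There are $i\le j-2$ with $e_i^+>0$ and $e_j^->0$. Let $I_-\ni i$ be the maximal interval on which $e^+>0$. Let $I_+\ni j$ be the maximal interval on which $e^->0$. Both are finite, and $m=\max I_-+1$ lies strictly between them. Put $\chi_-=e^+1_{I_-}$ and $\chi_+=e^-1_{I_+}$. By (10) and maximality, $L\chi_\pm<0$ on $I_\pm$. ∎

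If $u_m=u_{m+1}$, the recursion makes $u$ symmetric about $m+\frac12$. So a unimodal pulse is strictly monotone on both sides of a one-point or two-point maximum.

By a shift and a reflection we *normalise* it so that $u_0=\max u$ and
$$0\le\alpha:=u_0-u_{-1}\le\beta:=u_0-u_1.$$
Then $\beta>0$, and we put $t=\alpha/\beta\in[0,1]$. Since $g(u_0)-g(u_1)=(u_1-u_2)-\alpha$,
$$\kappa:=\frac{g(u_0)-g(u_1)}{\beta}>-t. \tag{11}$$

**Lemma 5.** Let $u$ be a normalised unimodal pulse. Let $\psi\ne0$ be a real solution of $L\psi=0$ tending to $0$ at both ends. Then $\eta=\psi/u$ is strictly monotone, and $\eta_{-1}\eta_1<0$.

*Proof.* For bounded $w$, summation by parts gives
$$w_n\psi_{n-1}-w_{n-1}\psi_n=\sum_{k\ge n}\psi_k(Lw)_k. \tag{12}$$
Taking $w=u$, we get
$$u_{n-1}u_n(\eta_n-\eta_{n-1})=b\sum_{k\ge n}u_k^{1+\sigma}\psi_k=-b\sum_{k<n}u_k^{1+\sigma}\psi_k .$$
So $\psi$ takes both signs. It suffices to show that $\psi$ has opposite strict signs on $\{n\ge1\}$ and $\{n\le-1\}$.

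By (T) we may assume that $\psi_n>0$ for large $n$. Take $w=-e^-$ in (12). Both $w$ and $Lw$ are positive on $\{n\ge1\}$, so downward induction gives $\psi_n>0$ for all $n\ge1$. Moreover $w_0=-\alpha$, $w_1=\beta$ and $(Lw)_1=\beta A$, where $A:=g'(u_1)-\kappa>0$. So (12) at $n=1$ gives
$$\psi_0/\psi_1>A-t. \tag{13}$$
This step uses only the decay at $+\infty$.

If $t=0$, then $\psi>0$ on $\{n\ge0\}$. By the mirror argument, $\psi$ has one strict sign on $\{n\le-1\}$, and we are done.

If $t>0$, the mirror argument shows that $\psi$ has one strict sign on $\{n\le-1\}$ and that $\psi_0/\psi_{-1}>-1/t$. It remains to exclude the case $\psi_0<0<\psi_{\pm1}$. In that case $A<t\le1$, and
$$g'(u_0)=\frac{\psi_1+\psi_{-1}}{\psi_0}<-\frac1{t-A}-t.$$
By (11), the number $B:=\kappa-g'(u_0)$ then satisfies
$$B>\frac1{1-A}\ge4A. \tag{14}$$
On the other hand, Taylor's formula gives
$$A=\beta\int_0^1(1-\tau)\,h''(u_1+\tau\beta)\,d\tau,\qquad B=\beta\int_0^1\tau\, h''(u_1+\tau\beta)\,d\tau.$$
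If $\sigma\le1$, then $h''$ is nonincreasing. So $B\le A$, contradicting (14).

If $\sigma>1$, put $x=u_1/u_0$ and $K=bu_0^\sigma/\sigma$. From $\alpha+\beta=h(u_0)<Ku_0$ we get $K>(1+t)(1-x)$. A direct computation gives
$$A=\frac K{1-x}\Big[1-x^\sigma\big(1+\sigma(1-x)\big)\Big].$$
Since $A<t$, the bracket is less than $t/(1+t)\le\frac12$. Put $y=-\sigma\log x\ge\sigma(1-x)$. Then $e^{-y}(1+y)>\frac12$, so $y<2$. Thus $\max h''\le e^2\min h''$ on $[u_1,u_0]$, and
$$\frac{B-4A}\beta=\int_0^1(5\tau-4)\,h''(u_1+\tau\beta)\,d\tau\le\tfrac1{10}\max h''-\tfrac85\min h''<0.$$
This again contradicts (14). ∎

### 4.4 Openness

A zero of $F$ is of type I as soon as
$$-\pi/\sigma<\theta_{-N}<0<\theta_N<\pi/\sigma,\qquad 0<\varphi_n<\pi\quad(-N<n\le N). \tag{15}$$
Indeed, by Lemma 3 its tails stay in the respective strips and have $|\varphi_n|<\pi/2$. Then (8) gives $\varphi_n>0$ in the tails. Condition (15) is open, so (O) holds at all non-real admissible solutions.

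Now let $z$ be of type R. Nearby real zeros are unimodal, because the strict inequalities persist and the tails are monotone.

Suppose that non-real zeros $z^j$ of $F_{b_j}$ tend to $z$, with $b_j\to b$. Along a subsequence, the unit vectors $\theta^j/|\theta^j|\in\mathbb R^{2N+1}$ tend to some $\eta$. Since $F$ is real on real vectors, taking imaginary parts gives $DF_b(z)\eta=0$. By (T) and Lemma 5, $\eta$ is strictly monotone and $\eta_{-N}\eta_N<0$. So $z^j$ or its conjugate satisfies (15) for large $j$. This proves (O).

### 4.5 Compactness

The constants below are uniform when $b$ is bounded below. By passing to a subsequence and conjugating, we may assume that all $z^j$ have the same type.

**Type R.** Normalise the pulses. Since $h'(1)=b$, there is $u_*\in(0,1)$, depending only on $\sigma$, with $h'\ge b/2$ on $[u_*,\infty)$.

Suppose $u_{M+1}\ge u_*$. Then the differences $e_n^+>0$ satisfy $e^+_{n+1}+e^+_{n-1}\le(2-b/2)e^+_n$ for $1\le n\le M$. Summing against $\sin\frac{\pi n}{M+1}$ gives
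$$2\cos\frac\pi{M+1}\le2-\frac b2. \tag{16}$$
This bounds $M$. The same argument applies on the left.

By (9), a subsequence of the pulses converges pointwise to a nonnegative unimodal solution with $u_0\ge1$. It is positive, since a zero would propagate to all sites. Its limits at $\pm\infty$ are zeros of $h$ in $[0,u_*]$, so they equal $0$. By monotonicity, the convergence is tight.

**Type I.** Shift so that $\theta_{-1}<0\le\theta_0$. Call a site $n\ge1$ *inner* if $\sigma\theta_n\le\pi/2$, and *outer* otherwise. The inner sites form an initial segment.

For inner sites $k\ge n\ge1$ we have $S(\theta_k)\ge\frac2\pi\theta_k\ge\frac2\pi\varphi_n$. So (8) gives
$$\sum_{k\ge n,\ k\text{ inner}}r_k^{2+\sigma}\le\frac\pi{2b}\,r_{n-1}r_n\qquad(n\ge1). \tag{17}$$
At outer sites $\operatorname{Re}W(z_n)\ge2+b/\sigma$. So Lemma 1 gives $r_n\le qr_{n-1}$ there, with $q<1$.

Together with (9), these two facts give
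$$\sup_{k\ge n}r_k\le Cr_n^{1/(2+\sigma)}\quad(n\ge0),\qquad \min_{0\le n\le2M}r_n\le C\big(M^{-1/(2+\sigma)}+q^M\big). \tag{18}$$
For the second bound, note that either the sites $1,\dots,M$ are all inner or the sites $M,\dots,2M$ are all outer. The mirror estimates hold for $n\le-1$. Hence $r_n^j\to0$ as $|n|\to\infty$, uniformly in $j$.

*No site vanishes in the limit.* Suppose $r_m^j\to0$ along a subsequence, say with $m\ge0$. By (18), $r_k^j\to0$ for all $k\ge m$. Since $|\theta_n^j|\le\pi(|n|+1)$, we have $W(z_n^j)u_n^j\to0$ whenever $r_n^j\to0$. The recursion then gives $r_n^j\to0$ for every $n$. This contradicts (9) and the uniform decay.

So a subsequence converges tightly to a solution $z$ with
$$0\le\varphi_n\le\pi,\qquad\sigma|\theta_n|\le\pi,\qquad\theta_{-1}\le0\le\theta_0.$$
It remains to show that $z$ is admissible.

*The bound $\sigma|\theta_n|\le\pi$ is strict.* If $\sigma\theta_m=\pi$, then $\sigma\theta_n=\pi$ for all $n\ge m$. By Lemma 3, $p_n=z_n-z_{n-1}$ is then real and positive for large $n$. On the line $\sigma\theta=\pi$ we have $W>2$. The relation $e^{p_n}=W(z_n)-e^{-p_{n+1}}$ therefore shows, by downward induction, that every $p_n$ is real and positive. This contradicts $\theta_{-1}\le0$. The case $\sigma\theta_m=-\pi$ is symmetric.

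*If $\theta\not\equiv0$,* then (8) shows that $\theta$ takes both signs and that $\sin\varphi_n>0$ for all $n$. So $z$ is of type I.

*If $\theta\equiv0$,* we must show that $u$ is unimodal. The sequences $\theta^j/\varphi_0^j$ are bounded at $n=-1,0$. By (7), a subsequence converges pointwise to a nondecreasing $\eta$ with $\eta_{-1}\le0\le\eta_0$ and $\eta_0-\eta_{-1}=1$, and $\psi=u\eta$ solves $L\psi=0$.

The sequence $\psi$ cannot have two consecutive zeros. So $\psi>0$ on $\{n\ge1\}$ and $\psi<0$ on $\{n\le-2\}$. For $\chi$ finitely supported in $\{n\ge1\}$,
$$\langle L\chi,\chi\rangle=\frac{\psi_0}{\psi_1}\chi_1^2+\sum_{n\ge1}\psi_n\psi_{n+1}\Big(\frac{\chi_{n+1}}{\psi_{n+1}}-\frac{\chi_n}{\psi_n}\Big)^2\ge0.$$
Likewise $\langle L\chi,\chi\rangle\ge0$ for $\chi$ supported in $\{n\le-2\}$. Whatever the value of $m$, one of the two sequences in Lemma 4 would be supported in one of these half-lines. So $u$ is unimodal. This proves (C).

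### 4.6 The limit $b\to\infty$

For large $b$, Lemma 3 applies with $R=5$ and $\gamma=6$. So $P$ is defined on $\{\operatorname{Re}\zeta>-1\}$. Fix $\delta\in(0,1)$ such that $e^{-\delta}>u_*$, $\sigma\delta\le\pi/2$, and $|1-e^{-\sigma z}|\le\frac14$ for $|z|\le\delta$.

By (9), admissible solutions satisfy $|(W(z_n)-2)e^{-z_n}|\le4e^{4/b}$. The function $(W(z)-2)e^{-z}/b$ does not depend on $b$. It is bounded away from $0$ on the set
$$\{-1\le\operatorname{Re}z\le5,\ \ \sigma|\operatorname{Im}z|\le\pi,\ \ |z|\ge\delta\}.$$
So for large $b$, every site either is *active*, meaning $|z_n|<\delta$, or has $\operatorname{Re}z_n>5$. By (9), at least one site is active.

With our normalisations, only the sites $-1$ and $0$ can be active for large $b$. For type I, this follows from (17) and its mirror image. For type R, (16) with $M=1$ gives $u_{\pm2}<u_*$. Also $u_1<u_*$, since otherwise $\kappa\le2-b/2$, contrary to (11).

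By Lemma 3, the solution is determined by its active values. After a shift, these solve either
$$W(z_0)=2e^{-P(z_0)}$$
or
$$W(z_0)=e^{-P(z_0)}+e^{z_0-z_{-1}},\qquad W(z_{-1})=e^{-P(z_{-1})}+e^{z_{-1}-z_0}.$$
Each system can be written componentwise as
$$z=\Big(z-\int_0^ze^{-\sigma s}\,ds\Big)+O(1/b),$$
with the error measured in $C^1$. For large $b$, the right side is a contraction of the closed $\delta$-polydisc.

So each system has exactly one solution there, and its Jacobian is invertible. By uniqueness, the solution is real and symmetric. Since $P\ge\gamma$ on the real axis, it extends to a unimodal pulse. This pulse is nondegenerate by the description of decaying solutions in §4.2.

This proves (L), and Proposition 2 gives Theorem 2. ∎

## 5. Ground states: proof of Theorem 3

Action ground states exist (see [HJ, §1.2]), and so do minimisers of $H_d$ ([GKM, Proposition 1.1(a) and (3.21)]).

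**Reduction to pulses.** Let $d=1$. In (a), the modulus of a ground state is again a ground state. It is positive by the equation, and equality in $\|\nabla|v|\|_2\le\|\nabla v\|_2$ forces a constant phase. A normalized ground state has multiplier $\omega>0$, since otherwise it would be a positive concave sequence in $\ell^2$.

In (b), $\sqrt p$ is positive. Indeed, raising a zero next to a positive value to height $s$ gains order $s$ in the gradient term and costs only $O(s^2\log(1/s))$. A multiple of $\sqrt p$ then solves (2) with $\sigma=0$ and $b=2\varrho$.

So in each case a multiple of the minimiser (of $\sqrt p$ in (b)) is a pulse $u$. The second-order condition for a constrained minimum gives
$$\langle L\chi,\chi\rangle\ge0\quad\text{for all finitely supported }\chi\text{ with }\sum_n u_n^\nu\chi_n=0, \tag{19}$$
where $\nu=1+\sigma$ for action ground states and $\nu=1$ otherwise.

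The sequences $\chi_\pm$ of Lemma 4 have non-adjacent supports, so $L$ would be negative definite on their two-dimensional span. This is incompatible with (19). Hence $u$ is unimodal.

**The bond-centred pulse violates (19).** Let $u$ be this pulse, with $u_{-1}=u_0$. Let $\psi\neq0$ solve $L\psi=0$ and decay at $+\infty$. By (13) with $t=0$, we may take $\psi_n>0$ for $n\ge0$.

Define $\chi_n=\psi_n$ and $\chi_{-1-n}=-\psi_n$ for $n\ge0$. Then $L\chi$ vanishes outside $\{-1,0\}$, and
$$(L\chi)_0=-(L\chi)_{-1}=D(b)\psi_0,\qquad D(b)=g'(u_0)+1-\psi_1/\psi_0.$$
The function $D$ is continuous in $b$, by (T) and the continuity of the pulse. It never vanishes, by Theorem 2. Since $u_0\ge1$, we have $D(b)<3-b$. Hence $D(b)<0$ for all $b>0$.

Truncate $\chi$ to $[-1-M,M]$. The result is odd about $-\frac12$, so it satisfies the constraint in (19). Its quadratic form equals $2D\psi_0^2+2\psi_M\psi_{M+1}$, which is negative for large $M$.

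By Theorem 2, every minimiser therefore comes from the site-centred pulse, which has a single maximum. This proves (a), and (b) for $d=1$.

**Higher dimensions in (b).** Write $\mathbb Z^d=\mathbb Z\times\mathbb Z^{d-1}$. Let $m$ be the first marginal of $p$, and let $p_n$ be the conditional laws. By the triangle inequality,
$$\big\|\sqrt{p(n+1,\cdot)}-\sqrt{p(n,\cdot)}\big\|_2\ge\big|\sqrt{m_{n+1}}-\sqrt{m_n}\big|. \tag{20}$$
Together with the chain rule for entropy, this gives
$$H_d(p)\ge H_1(m)+\sum_nm_nH_{d-1}(p_n),$$
with equality for product measures.

So if $p$ minimises $H_d$, then $m$ minimises $H_1$, and in particular $m>0$. Equality must also hold in (20), which forces $p_{n+1}=p_n$ for all $n$. By induction, $p$ is a product of one-dimensional minimisers. (This reduction goes back to [GH].) ∎

## 6. Fine lattices: proof of Theorem 4

As in §5, we may take ground states to be positive.

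**Step 1: every ground state is even about a site.** In case (a) this is Theorem 3(a). In case (b) we use Fourier rearrangement, an idea from [LS].

Rescale to $\mathbb Z^d$. A ground state $u=(-\Delta+\omega)^{-1}u^3$ lies in $\ell^1$. So $\hat u$ is continuous on the torus, and $\hat u(0)>0$.

Define a real even sequence $v$ by $\hat v=|\hat u|$. It has the same quadratic form as $u$. Also $\|v\|_4\ge\|u\|_4$, because $|\hat u*\hat u|\le\hat v*\hat v$. By minimality, equality holds in both inequalities, and $v$ solves the same equation as $u$.

Thus $\hat v$ equals $\hat v*\hat v*\hat v$ times a positive function. The set $O=\{\hat v>0\}$ therefore satisfies $O+O+O\subset O$. It contains a neighbourhood of $0$, so it is the whole torus.

The equality $|\hat u*\hat u|=\hat v*\hat v$ now forces the continuous phase $e=\hat u/\hat v$ to satisfy $e(\xi)e(\xi')=e(\xi+\xi')$. So $e$ is a character, and $u$ is a lattice translate of $v$.

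**Step 2: the singular limit.** For a function $U$ on $\varepsilon\mathbb Z^d$, let $\tilde U$ be its piecewise-affine extension. Let $\bar U$ be its piecewise-constant extension on cubes centred at the sites. Their $L^r$ norms are comparable to the lattice norms, the $H^1$ norm of $\tilde U$ is comparable to the lattice $H^1$ norm, and $\|\tilde U-\bar U\|_2\le C\varepsilon\|\nabla U\|_2$.

Let $Q$ be the positive radial solution of $-\Delta Q+\omega Q=Q^{1+\sigma}$ in $H^1(\mathbb R^d)$. In case (a), $\omega$ is fixed by $\|Q\|_2^2=\mu$. We use the lattice version of the convergence theorem of [Do, BBDT], proved in [HJ, Theorems 1.1 and 1.3]:

> For positive ground states $U_\varepsilon$ there are $x_\varepsilon\in\mathbb R^d$ such that $\tilde U_\varepsilon(\cdot+x_\varepsilon)\to Q$ in $H^1(\mathbb R^d)$ as $\varepsilon\to0$. For normalized ground states, the multipliers tend to $\omega$.

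If $U_\varepsilon$ is even, then $\|Q(\cdot-x_\varepsilon)-Q(\cdot+x_\varepsilon)\|_2\to0$, so $x_\varepsilon\to0$. By the Sobolev inequality and interpolation, $\bar U_\varepsilon\to Q$ in $L^2\cap L^{2+\sigma}$.

**Step 3: uniqueness.** Suppose that along a sequence $\varepsilon\to0$ there are distinct even positive ground states $U^1,U^2$, with frequencies $\omega^1,\omega^2$. Let $(w,\lambda)$ be the positive multiple of $(U^1-U^2,\ \omega^1-\omega^2)$ with $\|w\|_{H^1}+|\lambda|=1$. Then
$$-\Delta_\varepsilon w+\omega^1w+\lambda U^2=Vw, \tag{21}$$
where $\bar V\to(1+\sigma)Q^\sigma$ in $L^{(2+\sigma)/\sigma}$.

Along a subsequence, $\lambda\to\lambda_0$, $\tilde w\rightharpoonup w_0$ in $H^1$, and $\bar w\to w_0$ in $L^{2+\sigma}_{\rm loc}$. The limit $w_0$ is even. Testing (21) with restrictions of smooth compactly supported functions gives
$$L_+w_0=-\lambda_0Q,\qquad L_+=-\Delta+\omega-(1+\sigma)Q^\sigma.$$
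The kernel of $L_+$ is spanned by the odd functions $\partial_iQ$ [We, Kw]. Since $L_+\partial_\omega Q=-Q$, it follows that $w_0=\lambda_0\partial_\omega Q$.

In case (b), $\lambda_0=0$. In case (a), equality of the masses gives $\langle w_0,Q\rangle=0$. Since $\langle\partial_\omega Q,Q\rangle>0$ for $\sigma<4$, again $\lambda_0=0$.

So $w_0=0$, and hence $\int\bar V\bar w^2\to0$. Testing (21) with $w$ gives $\|w\|_{H^1}\to0$, which contradicts the normalisation. ∎
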